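\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\anc}{\operatorname{anc}}
\newcommand{\ham}{\operatorname{ham}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}

\title{Polylog-Competitive Workload Re-Embedding\\ for Arbitrary Demands with $(1+\eps)$ Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A reconfigurable system can save network traffic by migrating processes that
communicate to a common server. Online balanced graph partitioning models this
task: $n=k\ell$ vertices reside on $\ell$ servers of size $k$, and an algorithm
pays for migrations and for requests between different servers.
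Polylogarithmic competitive ratios have been published only for restricted
demands, such as rings or patterns that admit a perfect partition.
We give a randomized $O_\eps(\log^8 n)$-competitive algorithm for
\emph{arbitrary} request sequences that needs capacity only $(1+\eps)k$, for any
fixed $\eps>0$. The algorithm runs in polynomial time, and its guarantee has no
additive term. The best previous ratio at this capacity was $O(k\ell\log k)$.
The result answers a question of Henzinger, Neumann, R\"acke and Schmid.
\end{abstract}

\section{Introduction}

The processes of a distributed application load the network only when they
talk across server boundaries. Virtualization lets an operator move processes
at runtime and so keep much of this traffic local. Moves are expensive, however,
servers have little spare room, and the traffic that would justify a move lies
in the future.

Avin et al.~\cite{ABLPS} formalized this tradeoff as \emph{online balanced graph
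partitioning}. There are $n=k\ell$ vertices on $\ell$ servers, and pairs of
vertices are requested one at a time. A request between two servers costs $1$,
and moving a vertex costs $\alpha\ge1$. The benchmark is an offline algorithm
that keeps $k$ vertices on every server. Deterministic algorithms have
competitive ratio $\Omega(k)$, even with much larger servers~\cite{ABLPS}.

Because of this lower bound, Henzinger, Neumann and Schmid~\cite{HNS} turned to
a \emph{learning variant}, in which all requests respect one hidden partition
and the online servers have capacity $(1+\eps)k$. With R\"acke, they later showed
that its randomized ratio is $\Theta(\log n)$ for fixed $\eps$~\cite{HNRS}. They
asked whether randomization also gives a polylogarithmic ratio in the general
model, where the communication pattern may change and need not fit the servers.

\subsection{Our Contributions}

We show that it does, with the same capacity as in the learning variant.

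\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/2)$ and all $k,\ell$ and $\alpha\ge1$, there is a
randomized online algorithm for servers of capacity $(1+\eps)k$ whose expected
cost on every request sequence is at most
\[
  2^{O(\eps^{-3}\log(1/\eps))}\cdot\log^8 n\cdot\OPT .
\]
For fixed $\eps$, it spends polynomial time per request.
\end{theorem}

For fixed $\eps$, this improves exponentially on the ratio $O(k\ell\log k)$ of
Rajaraman and Wasim~\cite{RW}. The ratio depends exponentially on $1/\eps$, as
does that of~\cite{HNRS} for the learning variant. When there are few servers we
avoid this: for online bisection ($\ell=2$) we obtain the ratio
$O(\eps^{-3}\log^6(n/\eps))$.

Capacities below $2k$ pose a specific difficulty. With capacity $2k$, any
collection of clusters of size at most $k$ can be placed greedily, and bisection
is trivial. With capacity $(1+\eps)k$, the clusters must also fit together, so a
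change in one cluster can force the algorithm to cut an unrelated one.

The algorithm has three stages. \emph{First}, it represents the vertices by
points that move in a metric space, so that requested pairs are close and the
total movement is at most polylogarithmic times $\OPT$. The main observation is
that matrix relative entropy controls the \emph{multiplicative} change of
distances along every matching. \emph{Second}, it decomposes the space at all
scales in a way that never separates close points. \emph{Third}, it refines each
coarse cell to an independent, geometrically distributed depth. An exchange
argument shows that the resulting pieces fit on the servers with high
probability.

\subsection{Organization}

Section~\ref{sec:model} defines the model. Sections~\ref{sec:metric},
\ref{sec:labels} and~\ref{sec:packing} present the three stages and prove the
competitive ratio. Section~\ref{sec:fast} gives the polynomial time
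implementation, and Section~\ref{sec:few} treats bisection. Related work,
including the origin of our tools, is discussed in Section~\ref{sec:related}.
Section~\ref{sec:conclusion} lists open problems.

\section{Model}\label{sec:model}

Let $V$ be a set of $n=k\ell$ vertices, where $k,\ell\ge2$ (the other cases are
trivial). An \emph{assignment} is a map $\pi\colon V\to\{1,\dots,\ell\}$. The
\emph{load} of server $i$ is $|\pi^{-1}(i)|$, and $\pi$ is \emph{balanced} if all
loads equal $k$. We put $d^\pi(u,v)=1$ if $\pi(u)\ne\pi(v)$, and $d^\pi(u,v)=0$
otherwise. Metrics may take the value zero on distinct points. For two maps on
$V$, $\ham(\cdot,\cdot)$ counts the vertices on which they differ.

All algorithms start from the same balanced assignment $\pi_0$. A request
$(u,v)$ costs $d^\pi(u,v)$, where $\pi$ is the current assignment. The algorithm
may then move vertices at cost $\alpha$ each. $\OPT$ is the least cost of an
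offline algorithm that uses only balanced assignments. The adversary is
oblivious.

\paragraph{Reduction to Collocation.}
In the \emph{collocation problem}, both the online and the offline algorithm
must answer each request with an assignment that puts its endpoints on one
server. The cost is the number of moves.

\begin{lemma}\label{lem:reduction}
A strictly $c$-competitive collocation algorithm yields a strictly
$8c$-competitive algorithm for the original problem, with the same capacity.
\end{lemma}
\begin{proof}
Forward each request to the collocation algorithm independently with
probability $1/\alpha$, and copy its $X$ moves. The assignment at the arrival of
a request is independent of that request's coin. So the expected communication
cost is $\alpha$ times the expected number of forwarded requests that arrive
separated. Each of these causes a move. The total expected cost is therefore at
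most $2\alpha\mathbb{E}[X]$.

An offline collocation algorithm can follow $\OPT$. When $\OPT$ pays for a
forwarded request, it collocates the pair by one swap and later undoes the swap,
using four moves. Its expected number of moves is at most $4\OPT/\alpha$. Hence
$\mathbb{E}[X]\le 4c\OPT/\alpha$.
\end{proof}

From now on we consider the collocation problem.

\paragraph{Parameters.}
We assume that $1/\eps\ge8$ is an integer and prove the load bound
$(1+8\eps)k$; rescaling $\eps$ gives the theorem. Let $\beta=\eps^{-2}$ and
\[
 Q=(4\beta+1)\bigl((2\beta+1)^{2/\eps}+1\bigr)^{4\beta+1}
  =2^{O(\eps^{-3}\log(1/\eps))}.
\]
For a large absolute constant $c_0$, set
\begin{gather*}
 H=\lceil c_0\log_2(Qn)\rceil,\qquad T=2^{H-1}-1,\qquad \delta=4^{-H},\qquad
 h=\lceil\log_2(4\beta n)\rceil,\\
 N=nH,\qquad L=144\ln N,\qquad \lambda=\frac1{4nN},\qquad
 \theta=\frac{\lambda}{3L2^h}.
\end{gather*}
Since $1/\theta=O(\beta n^3H^2)$ and $\beta\le Q$, we can choose $c_0$ so that
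\begin{equation}\label{eq:parameters}
 \delta n(T+1)\le1,\qquad 200H\delta\le\theta,\qquad \theta T\ge c_1H^5n,
\end{equation}
where $c_1$ is any prescribed constant.

\paragraph{Phases and Steps.}
The algorithm works in \emph{phases}, each of which starts from $\pi_0$. Within a
phase it maintains a metric $d_t$ on $V$, beginning with $t=0$. A request $e$ with
$d_t(e)\le\theta$ causes no action; we will ensure that it is already
collocated. Any other request triggers \emph{step} $t+1$ and is denoted
$e_{t+1}$. If a request would trigger step $T+1$, the phase is \emph{complete}.
The algorithm then returns to $\pi_0$ and treats that request in a new phase.

Until Section~\ref{sec:together} we fix one phase with $\tau$ steps,
$1\le\tau\le T$. Let $\pi_t$ be the optimal offline assignment for $e_t$, and let
$M=\sum_{t=1}^\tau\ham(\pi_{t-1},\pi_t)$. Then $M$ is at most the offline cost of
the phase plus $n$. In the first phase the term $n$ is not needed.

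\section{A Slowly Moving Metric}\label{sec:metric}

We arrange the steps in a tree with root $0$. The parent $p(t)$ of $t\ge1$ is
obtained by clearing the lowest nonzero bit of $t$. The set
$\anc(t)=\{t,p(t),\dots,0\}$ has at most $H$ elements. Every integer lies in at
most $H$ of the intervals $(p(t),t]$, since these are distinct dyadic intervals.
The order $0,1,2,\dots$ is a preorder traversal of the tree. Hence every metric
$\Delta$ on the steps satisfies
\begin{equation}\label{eq:tour}
 \sum_{t=1}^\tau\Delta(t-1,t)\le2\sum_{t=1}^\tau\Delta(p(t),t).
\end{equation}

Let $\cP$ be the polyhedron of metrics on $V$ that dominate, entrywise, a convex
combination of the metrics $d^\pi$ with $\pi$ balanced. We write $u^t$ for a copy
of vertex $u$ at step $t$, and call these $n$ copies \emph{layer $t$}.

\begin{proposition}\label{prop:metric}
A deterministic online algorithm computes metrics $d_0,\dots,d_\tau\in\cP$ and a
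metric $\rho$ on the union of the layers. Each step extends $\rho$ without
changing earlier distances, and the following hold.
\begin{enumerate}
\item[(a)] $d_0=d^{\pi_0}+\delta$ on distinct pairs, and $d_t(e_t)\le\theta/20$
 for $t\ge1$.
\item[(b)] $d_t(u,v)/3\le\rho(u^t,v^t)\le3d_t(u,v)$.
\item[(c)] $W:=\sum_{t=1}^\tau\sum_{u}\rho(u^t,u^{p(t)})=O(H^5M)$.
\end{enumerate}
\end{proposition}

We define $d_t$ in Section~\ref{sec:projection}, compare it with $d_{p(t)}$ in
Section~\ref{sec:matchings}, and construct $\rho$ in Section~\ref{sec:gluing}.

\subsection{The Projection Algorithm}\label{sec:projection}

We use positive semidefinite matrices indexed by $V\times\{0,\dots,T\}$. One may
view such a matrix as a Gram matrix, in which the vector of $(u,0)$ is the initial
position of $u$ and the vector of $(u,t)$ is its displacement between steps $p(t)$
and $t$. With $\mathbf 1_{u,s}$ denoting a standard basis vector, define
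\[
 q^t_{uv}=\sum_{s\in\anc(t)}(\mathbf 1_{u,s}-\mathbf 1_{v,s}),\qquad
 d_t[Y](u,v)=\tfrac12\,(q^t_{uv})^{\top}Yq^t_{uv}.
\]
The matrix relative entropy is
$D(Y'\|Y)=\tr(Y'\ln Y'-Y'\ln Y-Y'+Y)$. It is nonnegative and strictly convex in
$Y'$.

Let $X_0$ be the $n\times n$ matrix with entries $1-d^{\pi_0}(u,v)$. Let
$Y_0=(X_0\oplus0)+\delta I$, with $X_0$ in the block $V\times\{0\}$. In step $t$
the algorithm computes
\begin{equation}\label{eq:program}
 Y_t=\arg\min\bigl\{D(Y\|Y_0): Y\succeq0,\
 d_s[Y]\in\cP\text{ and }d_s[Y](e_s)\le\theta/20\text{ for }1\le s\le t\bigr\}.
\end{equation}
We set $d_t=d_t[Y_t]$ and $F_t=D(Y_t\|Y_0)$. This gives~(a). In particular
$\pi_0$ separates $e_1$, so $M\ge1$.

\begin{lemma}\label{lem:progress}
The matrices $Y_t$ exist and are positive definite. Moreover,
$F_\tau=O(H^2M)$, $F_\tau=O(nTH)$, and
$\sum_{t=1}^\tau D(Y_t\|Y_{p(t)})\le HF_\tau$.
\end{lemma}
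\begin{proof}
Let $b_1,\dots,b_\ell$ be the standard basis of $\mathbb R^\ell$. Define a matrix
$Z$ whose row $(u,0)$ is $b_{\pi_0(u)}$, whose row $(u,t)$ is
$b_{\pi_t(u)}-b_{\pi_{p(t)}(u)}$ for $1\le t\le\tau$, and whose other rows are
zero. For $Y^*=ZZ^\top$ we have $d_t[Y^*]=d^{\pi_t}$. So $Y^*$ is feasible at
every step, and by~\eqref{eq:parameters} so is $Y^*+\delta I$. The objective is
coercive and strictly convex, and thus has a unique minimizer. This minimizer is
positive definite, because a positive definite point is feasible and $x\ln x$ has
slope $-\infty$ at $0$.

The rows of $Z$ outside block $0$ have total squared norm
\[
 m=2\sum_t\ham(\pi_{p(t)},\pi_t)\le\min\{2HM,\,2nT\}.
\]
Hence $Z^\top Z=kI+E$ with $E\succeq0$ and $\tr E=m$. This matrix has the same
nonzero eigenvalues as $Y^*$, which gives
$\tr(Y^*\ln Y^*)\le n\ln k+m+m\ln(k+m)$. Also,
\[
 \tr(Y^*\ln Y_0)=n\ln(k+\delta)+m\ln\delta,\qquad
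 \tr Y_0-\tr Y^*=\delta n(T+1)-m.
\]
Therefore $F_\tau\le D(Y^*\|Y_0)\le m\ln((k+m)/\delta)+1=O(Hm+1)$.

The feasible sets in~\eqref{eq:program} are convex and nested. For $p<t$,
first-order optimality of $Y_p$ gives
\begin{equation}\label{eq:pythagoras}
 F_t-F_p-D(Y_t\|Y_p)=\langle\ln Y_p-\ln Y_0,\;Y_t-Y_p\rangle\ge0.
\end{equation}
Sum this for $p=p(t)$. Each increment $F_i-F_{i-1}\ge0$ is counted at most $H$
times.
\end{proof}

\subsection{Stability Along Matchings}\label{sec:matchings}

\begin{lemma}\label{lem:measurement}
Let $Y,Y'\succ0$, $0\preceq P\preceq I$ and $\gamma\in(0,1]$. Put
$a=\langle P,Y\rangle$, $a'=\langle P,Y'\rangle$ and $D=D(Y'\|Y)$. Then
\[
 a'\le(1+\gamma)a+D/\gamma\qquad\text{and}\qquad a\le(1+\gamma)a'+2D/\gamma.
\]
\end{lemma}
\begin{proof}
Let $s\in\mathbb R$. Expand the inequality $D(Y'\|\exp(\ln Y+sP))\ge0$. Then
apply the Golden--Thompson inequality $\tr e^{A+B}\le\tr(e^Ae^B)$ and the bound
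$e^{sP}-I\preceq(e^s-1)P$, which holds by convexity. This gives
\[
 D\ge sa'-\tr\exp(\ln Y+sP)+\tr Y\ge sa'-(e^s-1)a.
\]
Take $s=\gamma$ and $s=-\gamma$, and use $e^\gamma-1\le\gamma(1+\gamma)$ and
$1-e^{-\gamma}\ge\gamma/(1+\gamma)$.
\end{proof}

Set $\gamma=1/H$. In step $t$, with $p=p(t)$, the algorithm computes
$y^t\in\mathbb R_{\ge0}^V$ of minimum sum such that for all $u\ne v$,
\begin{equation}\label{eq:cover}
 y^t_u+y^t_v\ge\max\bigl\{d_t(u,v)-(1+\gamma)d_p(u,v),\;
 d_p(u,v)-(1+\gamma)d_t(u,v)\bigr\}.
\end{equation}

\begin{lemma}\label{lem:cover}
$\sum_u y^t_u\le3H^2D(Y_t\|Y_p)+n\delta$.
\end{lemma}
\begin{proof}
We first evaluate $d_t[Y_p]$. The constraints of step $p$ do not involve the
coordinates $(u,s)$ with $s>p$. Changing the sign of such a coordinate preserves
both the constraints and the objective. By uniqueness, the corresponding row of
$Y_p$ vanishes off the diagonal. Its diagonal entry minimizes
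$x\ln(x/\delta)-x$, and so equals $\delta$. Since $\anc(t)=\anc(p)\cup\{t\}$, we
get $d_t[Y_p]=d_p+\delta$ on distinct pairs.

Let $\omega$ be a fractional matching on $V$, and put
$P=\frac1{2H}\sum_{\{u,v\}}\omega_{uv}\,q^t_{uv}(q^t_{uv})^\top$. The sum is the
tensor product of the Laplacian of $\omega$, which has norm at most $2$, and the
all-ones matrix on $\anc(t)$, which has norm at most $H$. Thus
$0\preceq P\preceq I$. Moreover,
\[
 H\langle P,Y_t\rangle=\sum\omega_{uv}d_t(u,v),\qquad
 H\langle P,Y_p\rangle=\sum\omega_{uv}\bigl(d_p(u,v)+\delta\bigr).
\]
By Lemma~\ref{lem:measurement}, the $\omega$-weighted sum of the first term
in~\eqref{eq:cover} is at most $H^2D(Y_t\|Y_p)+n\delta$. That of the second term
is at most $2H^2D(Y_t\|Y_p)$.

By LP duality, $\sum_uy^t_u$ is the largest weight of a fractional matching, with
weights given by the right side of~\eqref{eq:cover}. Split this matching according
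to which term attains the maximum, and add the two bounds.
\end{proof}

\subsection{Gluing the Layers}\label{sec:gluing}

\begin{proof}[Proof of Proposition~\ref{prop:metric}]
Let $\kappa_t=(1+\gamma)^{|\anc(t)|-1}\le3$. Join $u^t$ and $v^t$ by an edge of
length $\kappa_td_t(u,v)$, and join $u^t$ and $u^{p(t)}$ by an edge of length
$3y^t_u$. Let $\rho$ be the shortest path metric.

Consider the moment when layer $t$ is added, and let $p=p(t)$. The new layer is
adjacent only to layer $p$. By~\eqref{eq:cover},
\[
 \kappa_pd_p(u,v)\le\kappa_td_t(u,v)+3y^t_u+3y^t_v.
\]
So a detour through layer $t$ can be replaced by an edge of layer $p$, and no
earlier distance changes.

The upper bound in~(b) is immediate. For the lower bound we show by induction
that $\rho(u^t,v^t)\ge d_t(u,v)/\kappa_t$, which is clear for $t=0$. A path
between points of layer $t$ consists of edges of that layer and of excursions into
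earlier layers. An excursion from $u^t$ to $v^t$ has length at least
\[
 3y^t_u+3y^t_v+d_p(u,v)/\kappa_p\ge d_t(u,v)/\kappa_t,
\]
again by~\eqref{eq:cover}. The triangle inequality for $d_t$ completes the
induction.

Finally, Lemmas~\ref{lem:progress} and~\ref{lem:cover} give
$W\le3\sum_{t,u}y^t_u\le9H^3F_\tau+3=O(H^5M)$.
\end{proof}

\section{A Stable Hierarchical Decomposition}\label{sec:labels}

We now partition the vertices at the \emph{levels} $j=0,\dots,h$. A pair at
distance at most $\theta$ may be requested arbitrarily often without triggering a
step. It must therefore be separated with probability exactly zero.

\begin{proposition}\label{prop:labels}
A randomized online algorithm assigns a label $a^t_j(u)$ to every vertex $u$ at
every step $t$ and level $j$, such that:
\begin{enumerate}
\item[(a)] if $a^t_j(u)=a^t_j(v)$, then $d_t(u,v)\le2^{-j}/4$;
\item[(b)] if $d_t(u,v)\le\theta$, then $a^t_j(u)=a^t_j(v)$;
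\item[(c)] $\mathbb E\bigl[\ham(a^t_j,a^{p(t)}_j)\bigr]
  \le2L2^j\sum_u\rho(u^t,u^{p(t)})$.
\end{enumerate}
\end{proposition}

The proof starts from fractional labels, makes nearly equal fractional labels
exactly equal, and then rounds them. The middle step uses the following map.

\subsection{Fusing Nearby Values}

For $x\in\mathbb R^V$, let $\Phi(x)$ be the unique $y\in\mathbb R^V$ that
minimizes
\[
 \tfrac12\sum_u(y_u-x_u)^2+\lambda\sum_{\{u,v\}}|y_u-y_v|.
\]

\begin{lemma}\label{lem:fuse}
\emph{(i)} $\|\Phi(x)-x\|_\infty\le\lambda n$.
\emph{(ii)} If $|x_u-x_v|\le2\lambda$, then $\Phi(x)_u=\Phi(x)_v$.
\emph{(iii)} $\|\Phi(x)-\Phi(x')\|_1\le\|x-x'\|_1$.
\end{lemma}
\begin{proof}
Let $y=\Phi(x)$. By optimality, $y_u=x_u-\lambda\sum_{w\ne u}s_{uw}$, where
$s_{uw}=-s_{wu}\in[-1,1]$ is a subgradient of $|\cdot|$ at $y_u-y_w$. This
gives~(i). If $y_u>y_v$, then $s_{uv}=1$ and $s_{uw}\ge s_{vw}$ for all other $w$.
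So $0<y_u-y_v\le x_u-x_v-2\lambda$, which gives~(ii).

For~(iii), define $y'$ and $s'$ from $x'$, and let $S=\{u:y_u>y'_u\}$. For
$u\in S$ and $w\notin S$ we have $y_u-y_w>y'_u-y'_w$, and hence
$s_{uw}\ge s'_{uw}$. The terms with $u,w\in S$ cancel in a sum over $S$. Thus
$\sum_{u\in S}(y_u-y'_u)\le\sum_{u\in S}(x_u-x'_u)$. Add the symmetric inequality
for $\{u:y_u<y'_u\}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:labels}}

Fix a level $j$ and let $r=2^{-j}/24$. The \emph{anchors} of step $t$ are the
points of the layers in $\anc(t)$, ordered by layer and then by vertex. There are
at most $N$ of them, and they serve as labels.

\paragraph{Fractional Labels.}
Let $g(s)=\max\{0,(N^{1-s}-1)/(N-1)\}$. For a point $o$ of these layers and an
anchor $c$, put
\[
 g_c=g(\rho(c,o)/r),\qquad x_c(o)=g_c\prod_{c'<c}(1-g_{c'}).
\]
The point $o$ is itself an anchor and $g(0)=1$. So $x(o)$ is a probability
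vector, supported on anchors that are within distance $r$ of $o$ and not later than
$o$. In particular, $x(u^{p(t)})$ is the same whether it is computed in step $p(t)$
or in step $t$.

To compare two points $o$ and $o'$, move each number $\rho(c,o)$ linearly to
$\rho(c,o')$ in unit time. The derivative of $x$ with respect to $g_c$ has
$\ell_1$-norm at most $2\prod_{c'<c}(1-g_{c'})$. Moreover,
$|g'|\le(g+\frac1{N-1})\ln N$. Summing over $c$ gives
\begin{equation}\label{eq:lipschitz}
 \|x(o)-x(o')\|_1\le2\Bigl(1+\frac N{N-1}\Bigr)\frac{\ln N}{r}\,\rho(o,o')
 \le L2^j\rho(o,o').
\end{equation}

\paragraph{Fusing.}
For each anchor $c$, apply $\Phi$ to the vector $(x_c(u^t))_{u\in V}$, subtract
$\lambda n$ from every entry, and replace negative entries by zero. Call the result
$(z^t_c(u))_{u\in V}$. By Lemma~\ref{lem:fuse}(i),
\[
 x_c(u^t)-2\lambda n\le z^t_c(u)\le x_c(u^t),\qquad\text{so}\qquad
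 \sum_cz^t_c(u)\ge1-2\lambda nN=\tfrac12.
\]
If $d_t(u,v)\le\theta$, then~\eqref{eq:lipschitz} gives
$|x_c(u^t)-x_c(v^t)|\le3\theta L2^h=\lambda$, and hence $z^t(u)=z^t(v)$. By
Lemma~\ref{lem:fuse}(iii) and~\eqref{eq:lipschitz},
\begin{equation}\label{eq:fused}
 \sum_u\|z^t(u)-z^{p(t)}(u)\|_1\le L2^j\sum_u\rho(u^t,u^{p(t)}).
\end{equation}

\paragraph{Rounding.}
For each level and anchor, draw an independent exponential variable $\xi_{j,c}$ of
rate $1$, and keep it for the whole phase. Let $a^t_j(u)$ be the anchor that
minimizes $\xi_{j,c}/z^t_c(u)$. Property~(b) follows. Two points with the same
label are within $\rho$-distance $2r$, so Proposition~\ref{prop:metric}(b)
gives~(a).

Two weight vectors $z,z'$ with $z_c,z'_c>0$ both select $c$ with probability
\[
 \frac1{\sum_{c'}\max\{z_{c'}/z_c,\;z'_{c'}/z'_c\}}
 \ge\frac{\min\{z_c,z'_c\}}{\sum_{c'}\max\{z_{c'},z'_{c'}\}}.
\]
So they select different anchors with probability at most
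$\|z-z'\|_1/\sum_c\max\{z_c,z'_c\}\le2\|z-z'\|_1$. With~\eqref{eq:fused} this
proves~(c). \qed

\section{Assigning Vertices to Servers}\label{sec:packing}

We cut the hierarchy into items that fit on the servers
(Section~\ref{sec:depths}), maintain their packing (Section~\ref{sec:repack}), and
then derive the competitive ratio (Section~\ref{sec:together}).

\subsection{Refining to Random Depths}\label{sec:depths}

At step $t$, a \emph{level-$j$ cell} is a class of vertices with the same labels
$a^t_0,\dots,a^t_j$. The level-$0$ cells are the \emph{top cells}. Let
$K=32Q\beta\ln(QnT)$. For every anchor $c$, draw once per phase an independent
\emph{depth} $J_c\in\{0,\dots,h\}$ with
\[
 \Pr[J_c\ge j]=\min\{1,K2^{-j}\}\qquad(0\le j\le h).
\]
A top cell $A$ with label $c$ has depth $J_A=J_c$. The \emph{name} of $u\in A$ is
$(a^t_0(u),\dots,a^t_{J_A}(u))$, and the \emph{items} are the classes of vertices
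with equal names. The items are \emph{$B$-packable} if they can be assigned,
unsplit, to the $\ell$ servers with all loads at most $B$.

The next lemma concerns a single step. It does not assume $d_t\in\cP$, which will
matter in Section~\ref{sec:fast}.

\begin{lemma}\label{lem:packable}
Fix labels that satisfy Proposition~\ref{prop:labels}(a). From them one can
compute a linear function $\Lambda$ on metrics, with nonnegative coefficients of
sum at most $2^h$, and a condition under which depths are called \emph{typical},
such that:
\begin{enumerate}
\item[(a)] $\Lambda(d_t)\le1/2$;
\item[(b)] the random depths are typical with probability at least $1-1/(nT)$,
 and the depths $J\equiv h$ are typical;
\item[(c)] if the depths are typical and $\Lambda(d^\pi)<1$ for some balanced
 $\pi$, then the items are $(1+3\eps)k$-packable.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\avg_C(d)=|C|^{-2}\sum_{u,v\in C}d(u,v)$. If the largest part of $C$ on one
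server of $\pi$ is a fraction $f$ of $C$, then $\avg_C(d^\pi)\ge1-f$.

If some top cell $A$ has more than $2k$ vertices, take $\Lambda=2\avg_A$ and call
all depths typical. Then~(a) holds, and~(c) is vacuous. So assume that every top
cell has at most $2k$ vertices.

\emph{Types.} A set $C$ is \emph{large} if $|C|\ge\eps k$. Its \emph{weight} is
$w(C)=\lfloor|C|/(\eps^2k)\rfloor$ if it is large, and $0$ otherwise. The weights
of disjoint subsets of $C$ sum to at most $w(C)$. A large set has $w(C)\ge1/\eps$,
and so
\begin{equation}\label{eq:weight}
 w(C)\,\eps^2k\le|C|\le(1+\eps)\,w(C)\,\eps^2k.
\end{equation}
The \emph{signature} of a top cell $A$ at level $j$ is the multiset of weights of
its large level-$j$ cells. It has at most $2/\eps$ elements, each at most $2\beta$.
Whenever the signature changes from one level to the next, the sum of $2w-1$ over
its elements decreases. So it changes at most $4\beta$ times.

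The \emph{type} of $A$ is the list of its successive distinct signatures, with
positions $i=0,1,\dots$. There are at most $Q$ pairs of a type and a position. Let
$j(A,i)$ be the first level at which $A$ has the signature in position $i$. We say
that $A$ \emph{reaches} $i$ if $J_A\ge j(A,i)$.

\emph{The function $\Lambda$.} Let $B_{A,j}(d)$ be $1/\eps$ times the sum of
$\avg_C(d)$ over the large level-$j$ cells $C\subseteq A$. Its coefficients sum to
at most $2\beta$, and $B_{A,j}(d_t)\le\beta2^{-j-1}$. For a type and a position
$i\ge1$, let $U$ be the set of top cells of this type with $K2^{-j(A,i)}<1$. Put
$\mu_{U,i}=\beta\sum_{A\in U}2^{-j(A,i)}$, and define
\[
 \Lambda=\sum_AB_{A,h}
 +\sum_{(U,i):\,U\ne\emptyset}\frac1{4Q\mu_{U,i}}\sum_{A\in U}B_{A,\,j(A,i)-1}.
\]
Then $\Lambda(d_t)\le n\beta2^{-h-1}+1/4\le1/2$, which is~(a). Since
$\mu_{U,i}\ge\beta|U|2^{-h}$, the coefficients sum to at most
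$2\beta n+2^h/2\le2^h$.

\emph{Typical depths.} The depths are typical if, for every type and position
$i\ge1$, all cells of that type outside $U$ reach $i$, and at least
$\lfloor4Q\mu_{U,i}\rfloor$ cells of $U$ do.

For random depths the first requirement always holds. The second is trivial unless
$4Q\mu_{U,i}\ge1$. In that case, the number of cells of $U$ that reach $i$ is a
sum of independent indicators with mean
\[
 K\mu_{U,i}/\beta\ge\max\{8Q\mu_{U,i},\;8\ln(QnT)\}.
\]
By the Chernoff bound, it is below half its mean with probability at most
$1/(QnT)$. A union bound proves the first part of~(b). The second part follows
because increasing depths keeps them typical.

\emph{Packing.} Let the depths be typical and let $\Lambda(d^\pi)<1$. Then
$B_{A,h}(d^\pi)<1$ for every $A$. Let $j_A$ be the first level with
$B_{A,j_A}(d^\pi)<1$. Each large level-$j_A$ cell of $A$ has more than a $1-\eps$
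fraction of its vertices on one server of $\pi$. Place it there. After doing so for
all $A$, each server holds at most $k/(1-\eps)$ vertices, and hence weight at most
$\beta/(1-\eps)$.

We transfer this packing to the actual items by permuting top cells of equal type.
Say that $A$ \emph{needs} $i\ge1$ if $j_A\ge j(A,i)$. This implies
$B_{A,j(A,i)-1}(d^\pi)\ge1$. As $\Lambda(d^\pi)<1$, at most
$\lfloor4Q\mu_{U,i}\rfloor$ cells of $U$ need $i$. So, within each type and for
every $i$, at least as many cells reach $i$ as need $i$.

Sort the cells of a type once by the last position they need and once by the last
position they reach. This gives a bijection $A\mapsto A'$ such that $A'$ has, at
some level $j'\le J_{A'}$, the signature that $A$ has at level $j_A$. For every
$A$, replace its large level-$j_A$ cells in the packing by the large level-$j'$
cells of $A'$, weight for weight.

Every large item now lies inside a placed cell. Put it on that cell's server. The
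weight of each server remains at most $\beta/(1-\eps)$. By~\eqref{eq:weight}, its
load is at most $(1+\eps)k/(1-\eps)\le(1+3\eps)k$. Finally, add the small items one
at a time to a least loaded server. Such a server has load at most $k$ before the
addition and at most $(1+\eps)k$ after it.
\end{proof}

\subsection{The Repacking Algorithm}\label{sec:repack}

We use the Steinitz lemma~\cite{GS}: vectors in $\mathbb R^q$ that have norm at
most $\Delta$ and sum to zero can be ordered so that all prefix sums have norm at
most $q\Delta$. It holds for every norm. In a minimal nonempty zero-sum family, the
prefix sums are distinct. Hence such a family of integer vectors with entries in
$[-\Delta,\Delta]$ has at most $(2q\Delta+1)^q$ members. Let $G$ be this bound for
$q=2\beta$ and $\Delta=4/\eps$, so that $G=2^{O(\eps^{-2}\log(1/\eps))}$.

\begin{lemma}\label{lem:repack}
Suppose that the items are $(1+5\eps)k$-packable at every step, and that at step
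$0$ they are the vertex sets of the servers of $\pi_0$. Then an online algorithm
keeps every item on one server, with all loads at most $(1+8\eps)k$. It uses at
most $4\min\{G,\ell\}/\eps$ moves, amortized, per change of the name of a vertex.
\end{lemma}
\begin{proof}
Let $\Psi$ be the total amount by which the loads exceed $(1+7\eps)k$. Initially
$\Psi=0$. In a step, every name that was already in use keeps its server, and new
names receive arbitrary servers. A name change causes at most one move and
increases $\Psi$ by at most one. Then, while some load exceeds $(1+8\eps)k$, we
apply one of two repairs. Only the final assignment is realized.

\emph{Case 1: some load exceeds $4k$.} Move one item, of size $s\le2k$, from that
server to a least loaded server. The excess of the source falls by $s$, and that
of the target rises by at most $\max\{0,s-\eps k\}$. So $\Psi$ falls by at least
$\min\{s,\eps k\}\ge\eps s/2$.

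\emph{Case 2: all loads are at most $4k$.} For each server $i$, let
$v_i\in\mathbb Z^{2\beta}$ count its large items by weight. Let $v'_i$ be the same
vector for a packing with loads at most $(1+5\eps)k$. The vectors $v_i-v'_i$ sum to
zero and have entries in $[-4/\eps,4/\eps]$. Partition the servers into minimal
zero-sum families. Let $S$ be a family that contains a server of load above
$(1+8\eps)k$. Then $|S|\le\min\{G,\ell\}$.

Remove all items from $S$, and put the large ones back according to the vectors
$v'_i$, $i\in S$. By~\eqref{eq:weight}, the resulting loads are at most
$(1+\eps)(1+5\eps)k\le(1+7\eps)k$. Add the removed small items one at a time to a
least loaded server among all $\ell$, which creates no excess. The repair costs at
most $4k|S|$ and lowers $\Psi$ by at least $\eps k$.

In both cases the cost is at most $4\min\{G,\ell\}/\eps$ times the decrease of
$\Psi$. In Case~2 some server of $S$ may be assumed to keep its index, but we do
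not use this; the one direct move per name change is counted separately below.
\end{proof}

Including the direct moves, the algorithm thus pays $O(\min\{G,\ell\}/\eps)$ per
name change; the bound in Lemma~\ref{lem:repack} refers to its repairs.

\subsection{Combining the Stages: The Ratio in Theorem~\ref{thm:main}}
\label{sec:together}

In each step the algorithm computes the metric, the labels and the names. If the
depths are not typical, it uses $J\equiv h$ for this step. Since $d_t\in\cP$ and
$\Lambda$ has nonnegative coefficients, some balanced $\pi$ satisfies
$\Lambda(d^\pi)\le\Lambda(d_t)\le1/2$. So the items are always
$(1+3\eps)k$-packable.

At step $0$, Propositions~\ref{prop:metric}(a) and~\ref{prop:labels} show that the
items are the vertex sets of the servers of $\pi_0$. We may therefore apply
Lemma~\ref{lem:repack}. After a request is processed, its endpoints are at distance
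at most $\theta$. They have the same name, and so they are collocated.

\paragraph{Cost of a Phase.}
If the names of $u$ at steps $t$ and $p(t)$ differ under the random depths, then
$a^t_j(u)\ne a^{p(t)}_j(u)$ for some $j$ that is at most the depth of $u$ at step
$t$. The depths are independent of the labels. By Proposition~\ref{prop:labels}(c)
and~\eqref{eq:tour}, the expected number of name changes in the phase is at most
\[
 2\sum_{j=0}^hK2^{-j}\cdot2L2^j\,W=4KL(h+1)W.
\]
A step with atypical depths adds at most $2n$ changes. In expectation this adds at
most $2nT/(nT)=2$ per phase. As $W=O(H^5M)$ and $M\ge1$, the expected cost of the
phase is
\[
 O\bigl((G/\eps)\,KLh\,H^5\bigr)M=2^{O(\eps^{-3}\log(1/\eps))}\log^8n\cdot M.
\]

\paragraph{Summing Over Phases.}
If $e_t=(u,v)$, then $\rho(u^{t-1},v^{t-1})>\theta/3$ and
$\rho(u^t,v^t)\le3\theta/20$. Hence
\begin{equation}\label{eq:step}
 \rho(u^{t-1},u^t)+\rho(v^{t-1},v^t)\ge\theta/6.
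\end{equation}
By~\eqref{eq:tour}, a complete phase has $\theta T/6\le2W=O(H^5M)$. For $c_1$ large
enough, \eqref{eq:parameters} gives $M\ge2n$. So the offline algorithm pays at least
$n$ in every complete phase. This covers our return to $\pi_0$, and also the term
$n$ in the next phase's value of $M$. The values $M$ of all phases and the costs of
all returns thus sum to at most three times the offline cost.
Lemma~\ref{lem:reduction} now gives the competitive ratio. \qed

\section{A Fast Algorithm}\label{sec:fast}

We now fix $\eps$ and prove the running time claim of Theorem~\ref{thm:main}. Then
$T$, $1/\delta$ and $2^h$ are polynomial in $n$. The obstacle is the constraint
$d_s[Y]\in\cP$. We replace it by the triangle inequalities and by those inequalities
$\Lambda(d_s[Y])\ge1$ that a failed packing attempt proves valid.

\paragraph{Generating Constraints.}
The scheme of Hochbaum and Shmoys~\cite{HS} assigns given items to $\ell$ servers
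in polynomial time, with maximum load within a factor $1+\eps$ of the optimum. A
choice of labels and depths is \emph{rejected} if the depths are typical and the
scheme returns a load above $(1+5\eps)k$. The items are then not
$(1+3\eps)k$-packable. By Lemma~\ref{lem:packable}(c), every balanced $\pi$
satisfies $\Lambda(d^\pi)\ge1$.

Step $t$ now proceeds in rounds. In a round, we compute $Y_t$ subject to all
constraints collected in the phase, and tentatively attach layer $t$ to $\rho$. We
then draw $R$ independent test copies of the variables $\xi$ and $J$, and one more
copy with $J\equiv h$. If a copy is rejected, we add its constraint
$\Lambda(d_t[Y])\ge1$ and start a new round.

Otherwise layer $t$ becomes final. We compute names from the persistent variables
$\xi$ and $J$ of the phase. If these are atypical or rejected, we use for this step
the names from the test copy with $J\equiv h$. In both cases we know a packing with
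loads at most $(1+5\eps)k$, as Lemma~\ref{lem:repack} requires. A suitable family
$S$ is found by enumerating the sets of at most $G$ servers.

\paragraph{Analysis.}
All added constraints hold for $Y^*$ and $Y^*+\delta I$, and those of step $t$
involve only $d_t[Y]$. So, for every outcome of the tests,
Proposition~\ref{prop:metric} holds except for the assertion $d_t\in\cP$. The
metrics and the phase boundaries are independent of the persistent variables. Hence
Proposition~\ref{prop:labels} holds as well.

Suppose that a new constraint changes the minimizer from $Y$ to $Y'$. Apply
Lemma~\ref{lem:measurement} with $\gamma=1/2$ and
$P=q^t_{uv}(q^t_{uv})^\top/(2H)$. It gives
$d_t[Y']\le\frac32d_t[Y]+2H\,D(Y'\|Y)$ entrywise. Therefore
\[
 1\le\Lambda(d_t[Y'])\le\tfrac34+2^{h+1}H\,D(Y'\|Y).
\]
By~\eqref{eq:pythagoras}, the objective rises by at least $2^{-h-3}/H$. It never
exceeds $O(nTH)$, so a step has at most $R_0=O(nTH^22^h)$ rounds.

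Choose $R=nTR_0$. Given the earlier rounds, the persistent variables and the $R$
test copies of a round are independent and identically distributed. By symmetry, the
probability that only the persistent copy is rejected is at most $1/(R+1)$. A union
bound over the rounds shows that it is rejected in the final round with probability
at most $1/(nT)$. This adds at most two expected name changes per phase. The
analysis of Section~\ref{sec:together} is otherwise unchanged.

\paragraph{Precision.}
We keep $Y_t$ defined as the exact minimizer, but use in place of $d_t$ a rational
metric $\hat d_t$ with $d_t\le\hat d_t\le d_t+\delta$. It is obtained by
approximating every distance between distinct vertices within $\delta/10$ and adding
$\delta/2$. The substitution adds $O(n\delta)$ in Lemma~\ref{lem:cover}. It
preserves~\eqref{eq:step} by~\eqref{eq:parameters}, and it keeps
$\Lambda(d_t)\le\Lambda(\hat d_t)\le1/2$.

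The ellipsoid method~\cite{GLS} reaches this accuracy in polynomial time, for the
following reasons. The program has polynomial size. Lemma~\ref{lem:measurement}
with $P=I$ bounds $\tr Y_t$ by a polynomial. On matrices of polynomial trace, the
objective is strongly convex with inverse polynomial modulus. Finally, for any
feasible offline sequence, all matrices within operator norm $\delta/(10H)$ of
$ZZ^\top+\delta I$ are feasible.

The remaining computations are linear programs, shortest paths, and the convex
quadratic program for $\Phi$. We round the numbers $x_c$ down and sample the
variables $\xi$ and $J$ with polynomially many bits, breaking ties in a fixed order.
This preserves Proposition~\ref{prop:labels}(a) and~(b), and changes the other
estimates by exponentially small amounts. The proof of Theorem~\ref{thm:main} is
complete. \qed

\section{Sample Application: Online Bisection}\label{sec:few}

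With few servers, one common depth suffices and the dependence on $\eps$ becomes
polynomial.

\begin{theorem}\label{thm:few}
For servers of capacity $(1+\eps)k$, there is a randomized algorithm with strict
competitive ratio $O(\ell^2\eps^{-3}\log^6(n/\eps))$. For online bisection the
ratio is $O(\eps^{-3}\log^6(n/\eps))$.
\end{theorem}
\begin{proof}
Set $Q=\beta$ in the parameters, so that $H=O(\log(n/\eps))$. Run the algorithm of
Section~\ref{sec:together} with all depths equal to
$j^*=\lceil\log_2(\beta\ell)\rceil$.

There are at most $\ell/\eps$ large items $C$, so
$\sum_C\avg_C(d_t)\le(\ell/\eps)2^{-j^*}/4<\eps$. As $d_t\in\cP$, some balanced
$\pi$ has $\avg_C(d^\pi)<\eps$ for all of them. Place each on the server that holds
most of it, and add the small items greedily. All loads are then at most
$k/(1-\eps)$, so Lemma~\ref{lem:repack} applies.

The expected number of name changes in a phase is
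$O(L2^{j^*}W)=O(\beta\ell H^6M)$, and each costs $O(\ell/\eps)$. The sum over the
phases is bounded as before.
\end{proof}

\section{Related Work}\label{sec:related}

Avin et al.~\cite{ABLPS} gave deterministic ratios of $O(k^2\ell^2)$ without
augmentation and $O(k\log k)$ with capacity $(2+\eps)k$. For bisection without
augmentation, Bienkowski and Schmid~\cite{BS} obtained the randomized ratio
$\tilde O(n^{7/4})$. For requests along a ring, R\"acke, Schmid and
Zabrodin~\cite{RSZ} obtained $O(\log^3n)$ with capacity $(2+\eps)k$. Basiak et
al.~\cite{BBET} study ring demands for bisection. They record that, for general
demands with augmentation, no randomized ratio below $O(n\log n)$ was known.

Several of our tools are borrowed. Projections in matrix relative entropy come from
online learning~\cite{TRW}, and scalar entropy projections are known to give
competitive recourse for packing and covering constraints~\cite{BBLS}. The tree on
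the steps is a form of the logarithmic method~\cite{BSa}. Matchings were used to
measure the $\ell_1$-distance to a Lipschitz function in~\cite{BRY}. Our fractional
labels are essentially those of Bartal's ball carving~\cite{Bartal}, the map $\Phi$
is one-dimensional convex clustering~\cite{HJBV}, and the rounding uses exponential
clocks~\cite{BNS}. Generating constraints from failed rounding attempts goes back to
Carr et al.~\cite{CFLP}.

In the static problem, Andreev and R\"acke~\cite{AR} achieve capacity $(1+\eps)k$ by
choosing pieces of a hierarchical decomposition with a dynamic program over rounded
sizes. Lemma~\ref{lem:packable} replaces this global choice by independent random
depths, which is what keeps the pieces stable over time.

Closest to our work are the papers on capacity $(1+\eps)k$: those on the learning
variant~\cite{HNS,HNRS} and the deterministic algorithm of~\cite{RW}.
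Lemma~\ref{lem:repack} adapts the bounded migration technique of Sanders, Sivadasan
and Skutella~\cite{SSS}, which also underlies~\cite{HNRS}. It uses the Steinitz
lemma in the manner of Eisenbrand and Weismantel~\cite{EW}. The algorithms
of~\cite{HNS,HNRS,RW} pack connected components of the request graph. Ours packs
cells of a changing metric, which lets it revise a cluster one vertex at a time.

\section{Conclusion}\label{sec:conclusion}

Randomization and any fixed fraction of spare capacity suffice for a
polylogarithmic competitive ratio, with no assumption on the demand. Two gaps
remain. We have not optimized the exponent $8$, whereas the learning variant has
ratio $\Theta(\log n)$. We also do not obtain a ratio polynomial in both $\log n$
and $1/\eps$ for every number of servers. In our proof the exponential dependence
arises only from Lemmas~\ref{lem:packable} and~\ref{lem:repack}.

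\begin{thebibliography}{99}\small
\bibitem{AR} K.~Andreev and H.~R\"acke. Balanced graph partitioning.
 \emph{Theory Comput. Syst.}, 2006.
\bibitem{ABLPS} C.~Avin, M.~Bienkowski, A.~Loukas, M.~Pacut and S.~Schmid.
 Dynamic balanced graph partitioning. \emph{SIAM J. Discrete Math.}, 2020.
\bibitem{Bartal} Y.~Bartal. Probabilistic approximation of metric spaces and its
 algorithmic applications. FOCS 1996.
\bibitem{BBET} M.~Basiak, M.~Bienkowski, G.~Even and A.~Tatarczuk. Online
 bisection with ring demands. arXiv:2602.10337, 2026.
\bibitem{BSa} J.~L.~Bentley and J.~B.~Saxe. Decomposable searching problems I:
 Static-to-dynamic transformation. \emph{J. Algorithms}, 1980.
\bibitem{BRY} P.~Berman, S.~Raskhodnikova and G.~Yaroslavtsev. $L_p$-testing.
 STOC 2014.
\bibitem{BBLS} S.~Bhattacharya, N.~Buchbinder, R.~Levin and T.~Saranurak. Chasing
 positive bodies. FOCS 2023.
\bibitem{BS} M.~Bienkowski and S.~Schmid. An improved subquadratic bound for
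 online bisection. arXiv:2305.01420.
\bibitem{BNS} N.~Buchbinder, J.~Naor and R.~Schwartz. Simplex partitioning via
 exponential clocks and the multiway cut problem. STOC 2013.
\bibitem{CFLP} R.~Carr, L.~Fleischer, V.~Leung and C.~Phillips. Strengthening
 integrality gaps for capacitated network design and covering problems. SODA 2000.
\bibitem{EW} F.~Eisenbrand and R.~Weismantel. Proximity results and faster
 algorithms for integer programming using the Steinitz lemma. SODA 2018.
\bibitem{GS} V.~S.~Grinberg and S.~V.~Sevast'yanov. Value of the Steinitz
 constant. \emph{Funct. Anal. Appl.}, 1980.
\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver. \emph{Geometric
 Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{HNRS} M.~Henzinger, S.~Neumann, H.~R\"acke and S.~Schmid. Tight bounds
 for online graph partitioning. SODA 2021.
\bibitem{HNS} M.~Henzinger, S.~Neumann and S.~Schmid. Efficient distributed
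 workload (re-)embedding. SIGMETRICS 2019.
\bibitem{HS} D.~S.~Hochbaum and D.~B.~Shmoys. Using dual approximation algorithms
 for scheduling problems: Theoretical and practical results. \emph{J. ACM}, 1987.
\bibitem{HJBV} T.~Hocking, A.~Joulin, F.~Bach and J.-P.~Vert. Clusterpath: An
 algorithm for clustering using convex fusion penalties. ICML 2011.
\bibitem{RSZ} H.~R\"acke, S.~Schmid and R.~Zabrodin. Polylog-competitive
 algorithms for dynamic balanced graph partitioning for ring demands. SPAA 2023.
\bibitem{RW} R.~Rajaraman and O.~Wasim. Improved bounds for online balanced graph
 re-partitioning. ESA 2022.
\bibitem{SSS} P.~Sanders, N.~Sivadasan and M.~Skutella. Online scheduling with
 bounded migration. \emph{Math. Oper. Res.}, 2009.
\bibitem{TRW} K.~Tsuda, G.~R\"atsch and M.~K.~Warmuth. Matrix exponentiated
 gradient updates for on-line learning and Bregman projection. \emph{JMLR}, 2005.
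\end{thebibliography}

\end{document}
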